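\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\fK}{\mathfrak{K}}
\numberwithin{equation}{section}
\numberwithin{table}{section}
\begin{document}
\title[Self-dual metrics of small signature]{Quotient singularities and self-dual metrics of small signature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
This article has three parts.
\begin{itemize}
\item[(i)] Every closed simply connected non-spin four-manifold with $|\tau|\geq C(\log\chi)^2$ is shown to be homeomorphic to a manifold with a self-dual or anti-self-dual metric. Here $C$ is a universal constant. The condition $\tau\neq0$ is necessary, so this settles the existence problem for these homeomorphism types outside a set of density zero.
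\item[(ii)] The metrics are obtained by resolving new conformally flat orbifolds. These are simply connected, have eight cyclic singularities, and have arbitrarily large Euler characteristic. They are unobstructed modulo a cyclic symmetry.
\item[(iii)] The orbifolds are built from hyperbolic three-manifolds whose geodesic boundary has a wide collar and normally generates the fundamental group.
\end{itemize}
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the question of which closed simply connected four-manifolds carry self-dual metrics.

The Weyl tensor of an oriented Riemannian four-manifold splits as $W^++W^-$ under the Hodge star. The metric is \emph{self-dual} if $W^-=0$, \emph{anti-self-dual} if $W^+=0$, and \emph{half conformally flat} in either case. These conditions depend only on the conformal class, and they also make sense on orbifolds. On a closed manifold $M$, the signature is
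\begin{align}\label{signature}
\tau(M)=\frac{1}{12\pi^2}\int_M\big(|W^+|^2-|W^-|^2\big)\,dV.
\end{align}
So half conformally flat metrics minimize $\int|W|^2$, and an anti-self-dual manifold has $\tau\leq0$. If $\tau=0$ the metric is conformally flat, and a simply connected example is then $S^4$ by Kuiper's theorem. See \cite{AHS}. To our knowledge, no other obstruction to existence has been found.

\begin{remark}
A change of orientation exchanges the two conditions. We work with anti-self-dual metrics throughout, and write
\[
X_{j,k}=j\,\CP^2\,\#\,k\,\overline{\CP}{}^2 .
\]
By the theorems of Donaldson and Freedman \cite{Don,Fre}, every closed simply connected smooth non-spin four-manifold is homeomorphic to some $X_{j,k}$. The necessary condition above is then $k>j$.
\end{remark}

Anti-self-dual metrics exist on $X_{0,k}$ for all $k$ \cite{Poon,DF,Floer,LeBrun}, and further families were produced from quotient singularities by Lock and Viaclovsky \cite{LV}. Scalar-flat K\"ahler metrics, which are anti-self-dual, exist on $X_{1,k}$ for $k\geq14$ by Kim, LeBrun and Pontecorvo \cite{KLP}, and for $k\geq10$ by Rollin and Singer \cite{RoS}. Taubes proved that every closed oriented four-manifold becomes anti-self-dual after adding enough copies of $\overline{\CP}{}^2$ \cite{Taubes}, but his theorem gives no topological bound for their number. As far as we know, every simply connected example in the literature with $b^+>0$ and known Betti numbers satisfies $2\chi+3\tau\leq0$. For $X_{j,k}$ this means $k\geq5j+4$.

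There is a reason to expect $k$ to be much larger than $j$. The anti-self-duality equation is governed by an elliptic complex with cohomology groups $H^i_{ASD}$, and on $X_{j,k}$ its index is
\begin{align}\label{index}
\sum_{i=0}^2(-1)^i\dim H^i_{ASD}=\tfrac12(15\chi+29\tau)=15+22j-7k.
\end{align}
The usual gluing theorems produce \emph{unobstructed} metrics, meaning that $H^2_{ASD}=0$. Since $\dim H^0_{ASD}\leq15$, such a metric requires $7k\geq22j$. Below this line the equation has more conditions than unknowns.

We show that solutions nevertheless exist almost all the way down to the line $k=j$.

\subsection{Self-dual metrics of small signature}

For relatively prime integers $1\leq q<p$, let $S(q,p)$ be the sum of the partial quotients in the ordinary continued fraction of $p/q$.

\begin{theorem}\label{main}
Let $p\geq3$, let $1\leq q<p$ be prime to $p$, and let $s\geq0$. There is a closed simply connected anti-self-dual four-manifold $M$ with
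\[
b^+(M)=p-1,\qquad \tau(M)=-4S(q,p)-s .
\]
If $s>0$, or if $\lceil p/q\rceil$ is odd, then $M$ is homeomorphic to $X_{j,k}$ with $j=p-1$ and $k=j+4S(q,p)+s$.
\end{theorem}

This is proved in Section \ref{proof_main}. The choice $q=1$, $s=0$ lies on the line $2\chi+3\tau=0$, but other choices of $q$ do far better. Table \ref{examples} lists some cases with $s=0$.

\begin{table}[ht]
\caption{Some anti-self-dual manifolds homeomorphic to $X_{j,k}$}
\label{examples}
\begin{tabular}{llrr}
\hline
$(p,q)$ & $(j,k)$ & $2\chi+3\tau$ & Index \eqref{index}\\
\hline\hline
$(5,2)$ & $(4,20)$ & $4$ & $-37$\\
$(8,3)$ & $(7,27)$ & $12$ & $-20$\\
$(13,5)$ & $(12,36)$ & $28$ & $27$\\
$(89,34)$ & $(88,128)$ & $316$ & $1055$\\
$(987,377)$ & $(986,1046)$ & $3888$ & $14385$\\
\hline
\end{tabular}
\end{table}

Every $p$ admits a $q$ for which $S(q,p)$ is small, and this gives our main conclusion.

\begin{corollary}\label{almost_all}
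There is a constant $C$ with the following property. If $X$ is a closed simply connected smooth non-spin four-manifold with
\[
|\tau(X)|\geq C\,\big(\log\chi(X)\big)^2,
\]
then $X$ is homeomorphic to a half conformally flat manifold.
\end{corollary}

Of the roughly $n^2/2$ homeomorphism types $X_{j,k}$ with $j+k\leq n$, at most $O(n\log^2n)$ are left undecided. In particular, no linear inequality bounds the Euler characteristic of a simply connected self-dual manifold by its signature.

\begin{corollary}\label{geography}
The ratios $\tau/\chi$ of closed simply connected self-dual four-manifolds are dense in $[0,1]$. There is a sequence of such manifolds with $\chi\to\infty$ and $\tau=O(\log\chi)$.
\end{corollary}

Both corollaries are proved in Section \ref{proof_corollaries}.

\begin{remark}
We identify our manifolds only up to homeomorphism, and do not know whether they are diffeomorphic to $X_{j,k}$. We do not treat spin manifolds. It also remains open whether $C(\log\chi)^2$ can be replaced by a constant.
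\end{remark}

\subsection{Conformally flat orbifolds}

We get around \eqref{index} by imposing a symmetry, so that only the invariant part of $H^2_{ASD}$ has to vanish. Let $L(q,p)\subset{\rm U}(2)$ be the group generated by ${\rm diag}(\zeta,\zeta^q)$, where $\zeta=e^{2\pi i/p}$.

\begin{theorem}\label{orbifold}
For $p,q$ as in Theorem \ref{main}, there is a compact oriented conformally flat four-orbifold $Q$, with an orientation-preserving isometric action of $G=\ZZ/p\ZZ$, such that:
\begin{itemize}
\item[(a)] $Q$ has exactly eight singular points, four of type $L(q,p)$ and four of type $L(p-q,p)$.
\item[(b)] $G$ fixes the singular points and infinitely many smooth points. At each of these it acts by diagonal unitary matrices in an oriented orbifold chart $\CC^2$, in which the orbifold group is also diagonal.
\item[(c)] The underlying space of $Q$ is simply connected, with Euler characteristic $2p$ and signature $0$.
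\item[(d)] $H^2_{ASD}(Q)^G=0$.
\end{itemize}
\end{theorem}

This is proved in Section \ref{proof_orbifold}. The orbifold has two pieces, modeled on $\HH^2\times S^2$ and $\HH^3\times\RR$. The first supplies the Euler characteristic. It is a quotient of a product of two surfaces, and its singularities kill the fundamental group. Resolving them costs only $4S(q,p)$ in signature.

Several ideas here have precedents. Resolutions of quotients of $\HH^2\times S^2$ were used by Rollin and Singer \cite{RoS}. Arranging hyperbolic pieces around a geodesic surface is in the spirit of Gromov and Thurston \cite{GT}. The obstruction space of a hyperbolic three-manifold times a circle was studied by Ache and Viaclovsky \cite{AV}. Equivariant connected sums of self-dual manifolds were treated by Pedersen and Poon \cite{PP}.

\subsection{Hyperbolic manifolds with wide collars}

The second piece is $N\times S^1$, for a hyperbolic manifold $N$. The conformal structures can be matched only if $\partial N$ has a wide collar, and $N$ must not add to the fundamental group. These requirements can be met together.

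\begin{theorem}\label{collar}
Let $p\geq3$ and $w>0$. There is a compact connected oriented hyperbolic three-manifold $N$, with connected totally geodesic boundary $\Sigma$ and an orientation-preserving isometric action of $\ZZ/p\ZZ$, such that:
\begin{itemize}
\item[(a)] $\Sigma/(\ZZ/p\ZZ)$ is a sphere with four cone points of order $p$. A generator rotates $\Sigma$ by $2\pi/p$ at two of the fixed points and by $-2\pi/p$ at the other two.
\item[(b)] $\pi_1(N)$ is normally generated by $\pi_1(\Sigma)$.
\item[(c)] $\Sigma$ has an embedded collar of width $w$.
\end{itemize}
\end{theorem}

This is proved in Section \ref{proof_collar}. The method, which combines circle packings, augmented links and Dehn filling, is adapted from Purcell and Souto \cite{PS}.

\section{Background}

\subsection{The deformation complex}

On an oriented Riemannian four-orbifold, let $\cK$ be the conformal Killing operator and let $\cD_\pm$ be the linearizations of $W^\pm$. If $W^+=0$, the deformation complex is
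\[
\Gamma(TM)\xrightarrow{\ \cK\ }\Gamma(S^2_0T^*M)\xrightarrow{\ \cD_+\ }\Gamma(S^2_0\Lambda^2_+).
\]
It is elliptic. Hence $\cD_+\cD_+^*$ is an elliptic operator, and on a compact orbifold $H^2_{ASD}=\ker\cD_+^*$.

On a conformally flat space the conformal Killing fields form a local system $\fK$ with fiber $\so(5,1)$. By Gasqui and Goldschmidt \cite{GG}, it has a fine resolution which begins
\begin{align}\label{resolution}
TM\xrightarrow{\ \cK\ }S^2_0T^*M\xrightarrow{(\cD_+,\cD_-)}S^2_0\Lambda^2_+\oplus S^2_0\Lambda^2_-\xrightarrow{\cD_+^*-\cD_-^*}S^2_0T^*M .
\end{align}
Taking invariants under a finite group is exact, so the same is true on orbifolds, and equivariantly.

\begin{lemma}\label{flat_lemma}
Let a finite group $G$ act by orientation-preserving isometries on a compact conformally flat four-orbifold $Q$. If $H^2(Q,\fK)^G=0$, then $H^2_{ASD}(Q)^G=0$.
\end{lemma}
\begin{proof}
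Let $z$ be invariant with $\cD_+^*z=0$. Then $(z,0)$ is closed in \eqref{resolution}, so $z=\cD_+h$ for some $h$. Therefore $\|z\|^2=\langle\cD_+^*z,h\rangle=0$.
\end{proof}

\subsection{Minimal resolutions}\label{resolutions}

The minimal resolution of $\CC^2/L(q,p)$ is simply connected and has negative definite intersection form. Its exceptional set is a chain of $\ell(q,p)$ spheres, the first of which has self-intersection $-\lceil p/q\rceil$. The duality between the chains for $q$ and $p-q$ gives
\begin{align}\label{lengths}
\ell(q,p)+\ell(p-q,p)=S(q,p),
\end{align}
see \cite{Pop}.

Calderbank and Singer \cite{CS} constructed scalar-flat K\"ahler asymptotically locally Euclidean metrics on these resolutions, invariant under the diagonal torus of ${\rm U}(2)$. The Burns metric on the blow-up of $\CC^2$ has the same properties. Adding a point at infinity turns each of these spaces into a compact anti-self-dual orbifold \cite{CLW}, and this orbifold has $H^2_{ASD}=0$ by LeBrun and Maskit \cite[Theorem 4.2]{LM}. The inversion $x\mapsto x/|x|^2$ identifies the tangent cone at the added point with the original cone. This identification reverses orientation and commutes with the torus.

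\subsection{Dehn filling}

The \emph{normalized length} of a slope on a cusp is its length on a horospherical torus, divided by the square root of the area of that torus. We use the following theorem of Hodgson--Kerckhoff \cite{HK} and Futer--Purcell--Schleimer \cite[Theorem 1.2]{FPS}, which builds on Brock--Bromberg \cite{BB}.

\begin{theorem}\label{filling}
For every sufficiently small $\epsilon>0$ there is $\delta>0$ with the following property. Let $X$ be an oriented hyperbolic three-manifold of finite volume. Choose a slope on each cusp, and suppose that the normalized lengths satisfy $\sum L_i^{-2}<\delta$. Then the filled manifold $X'$ is hyperbolic, and its $\epsilon$-thick part has a $2$-bilipschitz embedding in $X$. The composition of this embedding with $X\subset X'$ is homotopic to the inclusion of the thick part.
\end{theorem}

It is essential for us that $\delta$ does not depend on $X$.

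\section{Hyperbolic manifolds with wide collars}\label{proof_collar}

In this section we prove Theorem \ref{collar}. We may assume $w\geq1$. We first build a cusped orbifold $Y$ from a fine circle packing, and then obtain $N$ by Dehn filling a cyclic cover of $Y$.

\subsection{A polyhedron}

Regard the Poincar\'e disc $\mathbb D$ as the unit disc in the boundary of upper half-space $\HH^3$. Let $\Delta\subset\mathbb D$ be a geodesic triangle around the origin with angles $\pi/p$, $\pi/p$ and $0$. Its sides lie on circles $f_1,f_2,f_3$, numbered so that $f_1$ and $f_3$ are tangent at the ideal vertex.

Subdivide an equilateral triangle into $n^2$ congruent triangles. Add three mutually adjacent vertices, one for each side, and join each of them to all the vertices on its side. The result is a triangulation of the sphere. By the Andreev--Thurston theorem \cite[Chapter 13]{Thurston}, \cite{MR}, it is realized by a pattern of circles in which the added vertices correspond to $f_1,f_2,f_3$, the other circles lie in $\Delta$, and all remaining adjacencies are tangencies. We call these circles, including the $f_i$, \emph{old}.

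\begin{lemma}\label{small}
The largest Euclidean radius of a circle in $\Delta$ tends to zero as $n\to\infty$.
\end{lemma}
\begin{proof}
This is the length--area argument of \cite{RS}. Fix such a circle $c$. In the subdivided triangle, some side has combinatorial distance at least $n/3$ from $c$. For $1\leq i<n/3$ there are at most $6i$ circles at distance $i$ from $c$, and they contain a chain which separates $c$ from that side within $\Delta$.

Let $d_i$ be the sum of the diameters in this chain. The chains are disjoint and the total area is bounded, so $\sum d_i^2/i$ is bounded by the Cauchy--Schwarz inequality. Thus some $d_i$ is $O((\log n)^{-1/2})$. Since $\Delta$ is a Jordan domain, the region which that chain separates from a whole side has diameter tending to zero, uniformly in $c$.
\end{proof}

The old circles leave triangular interstices in $\Delta$. In each of these inscribe a \emph{new} circle, tangent to the three sides. Every interstice of the resulting pattern is bounded by two old circles and one new circle. It has a dual circle, orthogonal to these three. The circle $\partial\mathbb D$ is dual in the same way to $f_1,f_2,f_3$.

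The planes spanning all these circles bound a polyhedron $\Pi\subset\HH^3$ of finite volume, as in \cite[Chapter 13]{Thurston}. Call the faces from old and new circles \emph{white}, and those from dual circles \emph{black}. The black faces are triangles and meet the white faces orthogonally. The only other edges are $f_1\cap f_2$ and $f_2\cap f_3$, with dihedral angle $\pi/p$. The ideal vertices are the points of tangency.

Let $\beta$ be the black face spanning $\partial\mathbb D$. Let $u_0,u_1,u_2$ be the other black faces adjacent to the pairs $\{f_1,f_3\}$, $\{f_1,f_2\}$, $\{f_2,f_3\}$, respectively. By Lemma \ref{small}, the interstices in $\Delta$ also shrink uniformly. Hence
\begin{equation}\label{escape}
\begin{gathered}
\text{as $n\to\infty$, all faces other than $\beta,f_1,f_2,f_3$}\\
\text{leave every compact subset of $\HH^3$.}
\end{gathered}
\end{equation}

\subsection{A cusped orbifold}

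Let $Y_0$ be the double of $\Pi$ along its white faces. It is an oriented hyperbolic orbifold with two singular arcs of order $p$. Each black face doubles to a totally geodesic boundary component, to which we give the same name. These components are thrice-punctured spheres, except that $u_1,u_2$ each have one cone point and two punctures, and $\beta$ has two cone points and one puncture. Each pair of tangent white circles $x,y$ gives an annular cusp, denoted $xy$, which runs between two boundary components.

For white faces $x,y$, let $\gamma_{xy}$ be the loop which leaves $\Pi$ through $x$ and returns through $y$. These loops generate the orbifold fundamental group of $Y_0$, subject to
\[
\gamma_{xy}\gamma_{yz}=\gamma_{xz},\qquad \gamma_{f_1f_2}^p=\gamma_{f_2f_3}^p=1 .
\]
The core of the cusp $xy$ is conjugate to $\gamma_{xy}^{\pm1}$.

Any bijection between the punctures of two oriented thrice-punctured spheres is induced by an orientation-reversing isometry. We use this to glue boundary components.

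Let $x,y$ be tangent old circles other than the pair $f_1,f_3$. Their point of tangency lies on two black faces, with sides $x,y,h$ and $x,y,h'$, where $h,h'$ are new. Glue the corresponding boundary components so that the cusp $xy$ closes up to a torus cusp. There are two ways to do so:
\begin{itemize}
\item the \emph{straight} gluing joins $xh$ to $xh'$ and $yh$ to $yh'$;
\item the \emph{crossed} gluing joins $xh$ to $yh'$ and $yh$ to $xh'$.
\end{itemize}
The straight gluing identifies the two faces of $\Pi$ with each other, taking $x,y,h$ to $x,y,h'$, and does the same in the mirror copy.

Choose a spanning tree for the tangency graph of the old circles other than $f_2,f_3$. Use the crossed gluing for the edges of this tree, and the straight gluing for all other pairs. Call the result $Y_1$. Its boundary consists of $\beta,u_0,u_1,u_2$.

The cusps $xh$, with $x$ old and $h$ new, are joined into chains. If all gluings were straight, there would be one chain for each old circle $x$, and it would be closed unless $x$ is one of the $f_i$. Now introduce the crossed gluings one at a time, moving outward along the tree from $f_1$. Each of them absorbs one closed chain into the chain of $f_1$. So $Y_1$ has exactly four annular cusps:
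\begin{itemize}
\item $A_0=f_1f_3$, from $\beta$ to $u_0$;
\item $A_1$, from $u_0$ to $u_1$, containing every $xh$ with $x\neq f_2,f_3$;
\item $A_2$, from $u_1$ to $u_2$, made of the cusps $f_2h$;
\item $A_3$, from $u_0$ to $u_2$, made of the cusps $f_3h$.
\end{itemize}

Let $Y_1'$ be a second copy with the opposite orientation. Glue $u_1$ to $u_1'$ and $u_2$ to $u_2'$ by the identity. Glue $u_0$ to $u_0'$, compatibly with orientations, so that $A_0,A_1,A_3$ are joined to $A_1',A_0',A_3'$, respectively.

The result is an oriented hyperbolic orbifold $Y$ of finite volume, with geodesic boundary $\beta\sqcup\beta'$. It has a single annular cusp
\[
\alpha=A_0\cup A_1'\cup A_1\cup A_0',
\]
which runs from $\beta$ to $\beta'$. Denote its core by $m$. The torus cusps are the closed-up cusps $xy$ in the two copies, together with $A_2\cup A_2'$ and $A_3\cup A_3'$. When the cusps are truncated, $\beta\cup\alpha\cup\beta'$ becomes a sphere $B$ with four cone points of order $p$.

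\subsection{The fundamental group}

The orbifold fundamental group of $Y$ is generated by two copies of that of $Y_0$, amalgamated along $u_1$, and by one stable letter for each of the other gluings.

Each torus cusp is a cyclic chain of annuli. Let $\mu$ be their common core, and choose a curve $\lambda$ which runs once around the chain. These curves meet the gluing surfaces in a triangular pattern:
\begin{itemize}
\item on a cusp $xy$, the curve $\lambda$ crosses its own gluing surface once, and no other;
\item on $A_2\cup A_2'$, it crosses $u_2$ once and misses $u_0$;
\item on $A_3\cup A_3'$, it crosses $u_0$ once.
\end{itemize}

Define a homomorphism $\phi$ to $\ZZ/p\ZZ$ on each copy of $Y_0$ by $\phi(\gamma_{xy})=\chi_2(y)-\chi_2(x)$, where $\chi_2$ is $1$ on $f_2$ and $0$ on the other white faces. The straight gluings and the gluings along $u_1,u_2$ preserve $\phi$. It vanishes on the remaining gluing surfaces, since they do not meet $f_2$. So $\phi$ extends to $Y$, with arbitrary values on the stable letters. By the triangular pattern, we may choose these values so that $\phi(\lambda)=0$ on every torus cusp. Note that $\phi(m)=0$.

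Truncate the cusps of $Y$, and fill each torus along the slope $\lambda+p\nu\mu$, where $\nu$ is a large integer to be chosen later. We obtain a compact orbifold $O$ with boundary $B$, and $\phi$ descends to its orbifold fundamental group $\pi$.

\begin{lemma}\label{normal}
The kernel of $\phi:\pi\to\ZZ/p\ZZ$ is the normal closure of $m$.
\end{lemma}
\begin{proof}
Work in the quotient of $\pi$ by the normal closure of $m$. There, the core of every annulus in $\alpha$ is trivial. So in each copy of $Y_0$ we have $\gamma_{f_1f_3}=1$, and $\gamma_{xh}=1$ whenever $h$ is a new circle tangent to an old circle $x\neq f_2,f_3$.

Every new circle is tangent to such an $x$, and two such old circles which are tangent have a common new neighbor. Hence $\gamma_{xy}=1$ for all white faces $x,y\neq f_2$. The image of each copy of $Y_0$ is therefore generated by $\gamma_{f_1f_2}$. This element is carried by $u_1$, so the two images are the same cyclic group, of order dividing $p$.

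By the triangular pattern, the filling relations place the stable letters in this cyclic group, one after another. So the quotient has order at most $p$. It maps onto $\ZZ/p\ZZ$ by $\phi$, and the lemma follows.
\end{proof}

Let $N\to O$ be the $p$-fold cover determined by $\phi$. It is a manifold, because $\phi$ is injective on the local groups. Its boundary $\Sigma$ is connected, because $\phi$ is already surjective on $B$. The loops around the two cone points of $\beta$ are sent to $1$ and $-1$, and likewise for $\beta'$. This gives (a).

Every element of $\pi$ is the product of an element of $\pi_1(N)$ and an element carried by $B$. Hence every conjugate of $m$ in $\pi$ is conjugate, within $\pi_1(N)$, to an element of $\pi_1(\Sigma)$. So Lemma \ref{normal} gives (b).

\subsection{The hyperbolic structure and the collar}

Let $\widetilde Y$ be the corresponding $p$-fold cover of $Y$. Topologically, it is $N$ with the cores of the filling tori and the $p$ lifts of $m$ in $\Sigma$ removed.

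\begin{lemma}\label{short_arcs}
If $n$ is large, every arc in $\widetilde Y$ of length at most $8w$, with endpoints on $\partial\widetilde Y$, can be homotoped in $N$ into $\Sigma$, keeping its endpoints fixed.
\end{lemma}
\begin{proof}
Consider the neighborhood of a lift of $\alpha$ in which the horocycles homotopic to $m$ have length less than $1$. By the Shimizu--Leutbecher lemma, its double is embedded in the double of $\widetilde Y$. So it meets $\partial\widetilde Y$ only in the two standard cusps. An arc which starts at depth more than $8w$ in this neighborhood stays inside it, and the claim is clear for such an arc.

Any other arc starts over a compact subset $K$ of $\beta$ or $\beta'$ which does not depend on $n$. By \eqref{escape}, for large $n$ the $8w$-neighborhood of $K\cap\Pi$ in $\Pi$ meets no faces other than $\beta,f_1,f_2,f_3$. The arc therefore lies in a region isometric to the $8w$-neighborhood of $K$ in the Fuchsian end over $\beta$. Nearest-point projection homotopes it into the boundary.
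\end{proof}

The double $D\widetilde Y$ is a hyperbolic manifold of finite volume, and the double $DN$ is a Dehn filling of it. On the $p$ cusps coming from $\alpha$, the filling slope is the double of an arc crossing the annulus. On the other cusps, the slopes are lifts of $\lambda+p\nu\mu$.

A cusp of the first kind is rectangular, and the square of the normalized length of its slope is twice the ratio of the width of $\alpha$ to the length of $m$. The width of $\alpha$ is at least that of $A_0$, which lies between the faces $\beta$ and $u_0$. So this ratio tends to infinity with $n$, by \eqref{escape}. For fixed $n$, the other normalized lengths tend to infinity with $\nu$.

Fix a Margulis constant less than $1$. Choose $\epsilon$ so small that, in any closed hyperbolic three-manifold, the $\epsilon$-thin part has distance more than $4w$ from the complement of the Margulis tubes. Now choose $n$, and then $\nu$, so large that Lemma \ref{short_arcs} and Theorem \ref{filling} both apply.

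Then $DN$ is hyperbolic. A smooth finite group action on a closed hyperbolic three-manifold is conjugate to an isometric action \cite{DL}. So we may take the metric to be invariant under $\ZZ/p\ZZ$ and under the reflection in $\Sigma$. In particular, $N$ is hyperbolic with totally geodesic boundary. By Mostow rigidity, this choice of metric does not affect statements about free homotopy classes.

Suppose that (c) fails. Then there is a geodesic arc of length at most $2w$ which meets $\Sigma$ orthogonally at both ends. Its double is a closed geodesic $\gamma\subset DN$ of length at most $4w$ which crosses $\Sigma$. Both halves of $DN$ are convex, so no nonzero power of $\gamma$ is homotopic into either half.

Some nonzero power of $\gamma$ is represented by a loop of length at most $4w$ in the $\epsilon$-thick part. Indeed, if $\gamma$ meets the $\epsilon$-thin part, then it lies in a Margulis tube and is a multiple of the core. In that case we take a power of a shortest essential loop based on the boundary of the tube, or that loop itself, since it is enough to represent a nonzero power of the core, which has the same axis as $\gamma$. The shortest loop has length less than $1$ and avoids the $\epsilon$-thin part, so we use it.

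By Theorem \ref{filling}, our loop is homotopic in $DN$ to a loop of length at most $8w$ in $D\widetilde Y$. Either this loop lies in one half, or $\partial\widetilde Y$ cuts it into arcs to which Lemma \ref{short_arcs} applies. In both cases it is homotopic into one half of $DN$. This is impossible, since its geodesic representative crosses $\Sigma$. This proves (c), and completes the proof of Theorem \ref{collar}. \qed

\section{Conformally flat orbifolds}\label{proof_orbifold}

In this section we prove Theorem \ref{orbifold}.

\subsection{The construction}

There is a spherical triangle with angles $\pi/p$, $\pi/p$ and $\pi-\pi/p$. Its double is a sphere of curvature $1$ with two cone points of angle $2\pi/p$ and one of angle
\[
\vartheta=2\pi-2\pi/p .
\]
Near the last point the metric is $dr^2+\sin^2r\,dt^2$, with $t\in S^1=\RR/\vartheta\ZZ$. Choose $r_0$ so small that this description is valid for $r<2r_0$, and remove the disc $r<r_0$. What remains is an orbifold disc $P$ with two cone points of order $p$.

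Let $\widetilde P\to P$ be the $p$-fold cyclic cover in which a generator rotates by $2\pi/p$ at one fixed point and by $-2\pi/p$ at the other. It is a sphere with $p$ holes, and the holes are permuted freely.

Define $u_*>0$ by $\sin r_0=1/\cosh u_*$, and take $N$ from Theorem \ref{collar} with $w=u_*+1$. Let $u$ be the distance to $\Sigma$. On the collar, the substitution $\sin r=1/\cosh u$ gives
\begin{align}\label{mercator}
\frac{du^2+\cosh^2u\;g_\Sigma+dt^2}{\cosh^2u}=g_\Sigma+dr^2+\sin^2r\,dt^2 .
\end{align}
The numerator is the product metric on $N\times S^1$, and the right side is the product metric on $\Sigma$ times an annulus around $\partial P$. Both are conformally flat, since $\HH^3\times\RR$ and $\HH^2\times S^2$ are.

The group $(\ZZ/p\ZZ)^2$ acts on $\Sigma\times\widetilde P$. Let $H$ be the subgroup generated by $(1,q)$, and put
\[
E=(\Sigma\times\widetilde P)/H .
\]
The first factor of $(\ZZ/p\ZZ)^2$ maps isomorphically onto $G=(\ZZ/p\ZZ)^2/H$. The boundary of $E$ is $G$-equivariantly isometric to $\Sigma\times S^1$. By \eqref{mercator}, the space
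\[
Q=E\,\cup\,\big(\{u\geq u_*\}\times S^1\big)
\]
is a compact oriented conformally flat orbifold, on which $G$ acts conformally. We choose an invariant metric in the conformal class, and identify $\{u\geq u_*\}$ with $N$.

\subsection{Singularities and topology}

The group $H$ acts freely except at the $4\cdot2$ points fixed by both factors. There its generator acts by ${\rm diag}(\zeta^{\pm1},\zeta^{\pm q})$, and each pair of signs occurs twice. This gives (a). The group $G$ acts diagonally at these points. It also fixes pointwise the surfaces $\{x\}\times\widetilde P$, modulo $H$, for $x$ a fixed point in $\Sigma$, and it acts near their smooth points by a normal rotation. This gives (b).

The orbifold fundamental group of $E$ is the kernel of the homomorphism
\[
\pi_1^{orb}(B)\times\pi_1^{orb}(P)\longrightarrow G .
\]
The fundamental group of the underlying space is the quotient of this kernel by the local groups \cite{Arm}. Since the singular points are fixed by $G$, the local groups have the same normal closure in the kernel as in the whole product.

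Let $\rho_1,\dots,\rho_4$ and $\theta_1,\theta_2$ be the loops around the cone points of $B$ and $P$. They generate the product. The local groups impose relations $\rho_i=\theta_a^{\pm q}$ for all $i$ and $a$. As $q$ is prime to $p$, the quotient of the product is generated by $\theta_1$, and so it equals $G$. Hence the underlying space of $E$ is simply connected. By van Kampen's theorem and Theorem \ref{collar}(b), the underlying space of $Q$ is simply connected too.

We have $\chi(\Sigma)=4-2p$, $\chi(\widetilde P)=2-p$ and $\chi(N\times S^1)=0$. So the underlying space has
\[
\chi(Q)=\frac{(4-2p)(2-p)-8}{p}+8=2p .
\]
The groups $L(q,p)$ and $L(p-q,p)$ are conjugate by an orientation-reversing map, so their eta invariants cancel. Since $W=0$, the orbifold signature theorem, in the form recalled in \cite{LV}, gives $\tau(Q)=0$. This proves (c).

\subsection{The obstruction space}

By Lemma \ref{flat_lemma}, it remains to show that $H^2(Q,\fK)^G=0$. This is the orbifold cohomology of
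\[
Q/G=(B\times P)\cup_{B\times S^1}(O\times S^1),
\]
and we use the Mayer--Vietoris sequence. Each piece is the quotient of a manifold by a finite group, so the K\"unneth formula and Poincar\'e duality apply. Put
\[
U=H^1(B,\so(2,1)),\qquad U'=H^1(B,\RR^{2,1}).
\]
The two local systems are isomorphic, so $\dim U=\dim U'$. They have no cohomology in degrees $0$ and $2$. Also $H^1(B,\RR)=0$.

\medskip\noindent\emph{The piece $B\times P$.} The holonomy lies in ${\rm SO}(2,1)\times{\rm SO}(3)$, and
\[
\fK=\so(2,1)\oplus(\RR^{2,1}\otimes\RR^3)\oplus\so(3).
\]
The group $\pi_1^{orb}(P)$ is the free product of two cyclic groups, which act on $\RR^3\cong\so(3)$ by rotations about distinct axes. So $H^*(P,\RR^3)$ is one-dimensional and lies in degree $1$.

The holonomy of $\partial P$ is a nontrivial rotation, with axis $e$, say. Thus $H^1(\partial P,\RR^3)$ is spanned by $e\,dt$. The restriction map from $H^1(P,\RR^3)$ is onto, because $H^2(P,\partial P;\RR^3)$ is dual to $H^0(P,\RR^3)=0$. It is therefore an isomorphism. Since $P$ has the real cohomology of a point, we obtain
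\begin{align}\label{piece1}
H^1(B\times P,\fK)=U\oplus\RR\,dt,\qquad H^2(B\times P,\fK)=U'\,dt .
\end{align}

\medskip\noindent\emph{The boundary $B\times S^1$.} Here, and on $O\times S^1$,
\[
\fK=\so(3,1)\oplus\RR\oplus(\RR^{3,1}\otimes\RR^2).
\]
The circle acts trivially on the first two summands and rotates $\RR^2$ by $\vartheta\notin2\pi\ZZ$. So the last summand has no cohomology. Over $B$ we have $\so(3,1)=\so(2,1)\oplus(\RR^{2,1}\otimes e)$. Hence
\begin{align}\label{piece2}
\begin{split}
H^1(B\times S^1,\fK)&=U\oplus U'\oplus\RR\,dt,\\
H^2(B\times S^1,\fK)&=(U\oplus U')\,dt\oplus H^2(B,\RR),
\end{split}
\end{align}
and the groups \eqref{piece1} restrict isomorphically onto the summands of the same name.

\medskip\noindent\emph{The piece $O\times S^1$.} By Theorem \ref{collar}(b), $H^1(O,\RR)$ injects into $H^1(B,\RR)=0$. As $B$ is connected, duality then gives $H^2(O,\RR)=0$.

By Calabi--Weil rigidity \cite{Weil} and duality, the closed hyperbolic manifold $DN$ has no cohomology with coefficients in $\so(3,1)$. Apply the Mayer--Vietoris sequence to $DN$ and take invariants. It shows that $H^2(O,\so(3,1))=0$, and that $H^1(O,\so(3,1))$ restricts isomorphically onto a subspace $V\subset U\oplus U'$ with
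\[
V\oplus\overline V=U\oplus U' .
\]
Here $\overline V$ is the image of $V$ under the reflection in $\Sigma$, which acts by $1$ on $U$ and by $-1$ on $U'$. Both $V\cap U$ and $V\cap U'$ lie in $V\cap\overline V=0$, and $\dim V=\dim U$. So $V$ is a complement to $U$ and also to $U'$. We obtain
\begin{align}\label{piece3}
H^1(O\times S^1,\fK)=V\oplus\RR\,dt,\qquad H^2(O\times S^1,\fK)=V\,dt .
\end{align}

\medskip
Now compare \eqref{piece1}, \eqref{piece2} and \eqref{piece3}. In degree $1$, the Mayer--Vietoris map to the cohomology of $B\times S^1$ is surjective, because $U+V=U\oplus U'$. In degree $2$ it is injective, because $U'\cap V=0$. Therefore $H^2(Q,\fK)^G=0$. This proves (d), and completes the proof of Theorem \ref{orbifold}. \qed

\section{Self-dual constructions}

\subsection{Equivariant gluing}

The following is the equivariant form of the gluing theorem of \cite{DF,Floer,LS,KS,AV}. We include a proof, because it matters here that only the invariant obstructions are assumed to vanish.

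\begin{theorem}\label{gluing}
Let a finite group $G$ act by orientation-preserving isometries on compact anti-self-dual orbifolds $Z_0,\dots,Z_l$. For $1\leq i\leq l$, let $x_i\in Z_0$ and $y_i\in Z_i$ be fixed points, with the $x_i$ distinct, and suppose that the tangent cones at $x_i$ and $y_i$ are identified by an equivariant orientation-reversing isometry. Assume that there are no other singular points. If $H^2_{ASD}(Z_i)^G=0$ for all $i$, then the connected sum at these points admits an anti-self-dual metric.
\end{theorem}

\begin{proof}
All tensors below are $G$-invariant, and we write $\cD=\cD_+$. A trace-free symmetric endomorphism $h$ determines the metric $g(e^h\cdot,\cdot)$. Using $e^{h/2}$, we regard the self-dual Weyl tensor of this metric as a section of $S^2_0\Lambda^2_+$ for $g$.

Let $r$ be the distance to the marked points of $(Z_i,g_i)$, and put $t=-\log r$. Choose a conformal metric $\tilde g_i$ on their complement which equals $r^{-2}g_i$ near these points. It has cylindrical ends, on which it differs from the product metric by $O(e^{-2t})$, with all derivatives. Extend $t$ to a function which is bounded away from the ends, and define
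\[
\|f\|_k=\sum_{a\leq k}\|e^{2t/3}\nabla^af\|_{L^3(\tilde g_i)} .
\]
We fix $k=10$.

\medskip\noindent\emph{Step 1. On each $Z_i$, the operator $\cD$ has a right inverse $R_i$ with $\|R_if\|_{k+2}\leq C\|f\|_k$.}

Near the marked points $\cD_{\tilde g_i}=r^2\cD_{g_i}$. So in terms of $g_i$, we must solve $\cD h=f$ with $r^{a-2}\nabla^ah\in L^3$ for $a\leq k+2$, given that $r^a\nabla^af\in L^3$ for $a\leq k$.

By hypothesis, $\cD\cD^*$ is invertible on invariant sections. Solve $\cD\cD^*v=f$ with $v\in W^{4,3}\subset C^2$. Let $v_2$ be the second-order Taylor polynomial of $v$ at the marked points, multiplied by a fixed radial cutoff. Hardy's inequality bounds $r^{a-4}\nabla^a(v-v_2)$ in $L^3$ for $a\leq4$. Interior elliptic estimates on dyadic annuli extend this to $a\leq k+4$.

Cutting off linear vector fields gives a vector field $\xi$, depending linearly on $v_2$, such that $\cK\xi=\cD^*v_2$ at the marked points. Put
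\[
R_if=\cD^*(v-v_2)+(\cD^*v_2-\cK\xi).
\]
The last bracket is smooth and vanishes at the marked points, so it also satisfies the required bounds. Since $\cD\cK=0$, we have $\cD R_if=f$.

\medskip\noindent\emph{Step 2. A right inverse on the connected sum.}

Join the ends in pairs by $t\leftrightarrow2T-t$, and interpolate between the metrics on $|t-T|\leq1$. This gives metrics $g_T$ of uniformly bounded geometry. Define norms as above, with weight $e^{\frac23\min(t,2T-t)}$ on the necks. Then
\[
\|W^+(g_T)\|_k=O(e^{-4T/3}).
\]

Let $\{\psi_i\}$ be a partition of unity, with $\psi_i$ supported where $t\leq T+1$ in $Z_i$. Let $\eta_i$ be a cutoff on $Z_i$ which equals $1$ for $t\leq3T/2-1$ and $0$ for $t\geq3T/2$. On its support $g_T-\tilde g_i=O(e^{-T})$, and we identify the bundles of the two metrics. The operator
\[
Rf=\sum_i\eta_iR_i(\psi_if)
\]
is bounded uniformly in $T$.

The error $\cD_{g_T}Rf-f$ has two parts. The first comes from $g_T-\tilde g_i$, and has norm $O(e^{-T})\|f\|_k$. The second comes from derivatives of $\eta_i$. Where these are nonzero, the weight on the neck is $O(e^{-2T/3})$ times the weight on $Z_i$, so this part has norm $O(e^{-2T/3})\|f\|_k$. Hence, for large $T$, the operator $\cD_{g_T}$ has a uniformly bounded right inverse $R_T$.

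\medskip\noindent\emph{Step 3. The nonlinear equation.}

The equation to be solved is $W^+(g_T)+\cD_{g_T}h+\mathcal N(h)=0$, where $\mathcal N$ is a second-order operator vanishing quadratically at $h=0$. The weight is bounded below and the geometry is bounded. So Sobolev multiplication gives, for small $h,h'$ and uniformly in $T$,
\[
\|\mathcal N(h)-\mathcal N(h')\|_k\leq C\big(\|h\|_{k+2}+\|h'\|_{k+2}\big)\|h-h'\|_{k+2}.
\]
For large $T$, the map $f\mapsto-W^+(g_T)-\mathcal N(R_Tf)$ is therefore a contraction of a small ball of invariant sections. Its fixed point gives an anti-self-dual conformal structure of class $C^{10}$. Such a structure is real analytic in a compatible atlas, by the twistor construction \cite{AHS}.
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{proof_main}

Let $Z_0=Q$ be the orbifold of Theorem \ref{orbifold}. Mark its eight singular points, together with $s$ smooth fixed points as in Theorem \ref{orbifold}(b). For each singular point, let $Z_i$ be the compactified Calderbank--Singer space with the same group. For each smooth marked point, let $Z_i$ be the compactified Burns metric, which is $\overline{\CP}{}^2$.

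By Theorem \ref{orbifold}(b), the group $G$ acts on each $Z_i$ through the diagonal torus, in such a way that the tangent cones match. By Section \ref{resolutions} and Theorem \ref{orbifold}(d), the invariant obstructions vanish. So Theorem \ref{gluing} gives an anti-self-dual metric on the manifold $M$ obtained from $Q$ by resolving the singularities and blowing up $s$ points.

Each cone has been replaced by a simply connected space, so $M$ is simply connected. By Theorem \ref{orbifold}(c), we have $b^+(Q)=b^-(Q)=p-1$. The added spheres span a negative definite subspace, of dimension
\[
4\,\ell(q,p)+4\,\ell(p-q,p)+s=4S(q,p)+s
\]
by \eqref{lengths}. This gives the stated values of $b^+(M)$ and $\tau(M)$.

If $s>0$ or $\lceil p/q\rceil$ is odd, then $M$ contains a sphere of odd self-intersection. Its intersection form is then odd and indefinite, so $M$ is homeomorphic to $X_{j,k}$ by Freedman's theorem \cite{Fre}. \qed

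\subsection{Proof of Corollaries \ref{almost_all} and \ref{geography}}\label{proof_corollaries}

Larcher \cite{Larcher} proved that for every $p\geq3$ there is a $q$ prime to $p$ with
\[
S(q,p)=O\big(\log p\,(\log\log p)^2\big)\quad\text{as }p\to\infty;
\]
see \cite{ABH} for a refinement. In particular, there is a constant $C'$ such that $q$ can always be chosen with $S(q,p)\leq C'(\log p)^2$.

Let $X$ be as in Corollary \ref{almost_all}, oriented so that $\tau(X)<0$. It is homeomorphic to $X_{j,k}$ with $k>j$, and $\chi(X)\geq3$. Take $C\geq\max(9,4C'+1)$.

If $j=0$, we use the metrics of \cite{LeBrun}. If $j=1$, then $k\geq10$, and we use those of \cite{RoS}. If $j\geq2$, put $p=j+1\leq\chi(X)$ and choose $q$ as above. Then $s=k-j-4S(q,p)$ is positive, and Theorem \ref{main} applies. This proves Corollary \ref{almost_all}.

For Corollary \ref{geography}, reverse the orientation. Given $c>1$, Corollary \ref{almost_all} applies to $X_{j,k}$ with $k=\lfloor cj\rfloor$ for all large $j$, and $|\tau|/\chi$ tends to $(c-1)/(c+1)$. These limits fill the interval $(0,1)$.

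Finally, let $p=F_n$ and $q=F_{n-2}$ be Fibonacci numbers, with $n\geq5$, and take $s=0$. Then $S(q,p)=n-1$, so Theorem \ref{main} gives manifolds with
\[
|\tau|=4(n-1),\qquad \chi=2F_n+4(n-1).
\]
Since $F_n$ grows exponentially, $|\tau|=O(\log\chi)$. \qed

\end{document}
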